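\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\gf}{\mathfrak g}\newcommand{\kf}{\mathfrak k}\newcommand{\pf}{\mathfrak p}
\newcommand{\af}{\mathfrak a}\newcommand{\mf}{\mathfrak m}\newcommand{\nf}{\mathfrak n}
\newcommand{\tf}{\mathfrak t}\newcommand{\hf}{\mathfrak h}\newcommand{\uf}{\mathfrak u}
\newcommand{\U}{\mathcal U}\newcommand{\cZ}{\mathcal Z}\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}\newcommand{\X}{\mathcal X}\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
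\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Uniform comparison of norms]{The Casselman--Wallach theorem with constants independent of the module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected reductive algebraic group, with Lie algebra $\gf$ and maximal compact subgroup $K$. A norm $p$ on a Harish-Chandra module $V$ is \emph{$G$-continuous} if the completion $V_p$ carries a Banach representation $\pi$ of $G$ whose module of $K$-finite vectors is $V$. Write $p_k$ for the $k$-th Sobolev norm of $p$, formed with a fixed basis of $\gf$. In the formulation of Bernstein and Kr\"otz \cite[Theorem 1.1]{BK}, the Casselman--Wallach theorem \cite{Cas,W2} says that any two $G$-continuous norms satisfy
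\[
p\le C\,q_k .
\]
Here $C$ and $k$ depend on $V$, $p$ and $q$. In a spectral decomposition $V$ runs through an unbounded family, and the inequality is of little use unless $C$ is under control. This paper gives such control for all irreducible modules at once.

Fix a faithful algebraic representation of $G$ in which $K$ is orthogonal, and put $\|g\|=\tr(gg^t)+\tr(g^{-1}g^{-t})$. For a positive integer $r$, we say that $p$ has \emph{growth $r$} if
\[
p(\pi(g)v)\le r\|g\|^r p(v)\qquad(g\in G,\ v\in V_p).
\]
Every $G$-continuous norm has growth $r$ for some $r$, and isometric norms have growth $1$. For an infinitesimal character $\chi$, let $\delta(\chi)$ be the least distance to $\Z$ of those numbers $\la\chi,\alpha^\vee\ra$, $\alpha$ a root, which are not integers. We truncate $\delta(\chi)$ at $1$, and put $\delta(\chi)=1$ if $\chi$ is integral.

\begin{thm}\label{main}
Suppose that $G$ is connected and semisimple. For every $r$ there is an $N$, depending only on $G$ and $r$, with the following property. If $V$ is an irreducible Harish-Chandra module with infinitesimal character $\chi$, and $p,q$ are $G$-continuous norms on $V$ of growth $r$, then
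\[
p(v)\,q(u)\le N\,\delta(\chi)^{-N}\,p_N(u)\,q_N(v)\qquad(u,v\in V).
\]
\end{thm}

Thus the values of the two norms on a single vector determine the comparison everywhere. The size of $\chi$ does not appear, because its powers are absorbed by the Sobolev norms. On vectors $u\in V[\tau]$ and $v\in V[\tau']$ of given $K$-types the assertion becomes
\begin{equation}\label{types}
p(v)\,q(u)\le \Big(\frac{2+|\chi|+|\tau|+|\tau'|}{\delta(\chi)}\Big)^{N}p(u)\,q(v).
\end{equation}
The case $r=1$ covers the whole unitary dual. For integral $\chi$ the constant in the theorem is absolute. In general a negative power of $\delta(\chi)$ is necessary (Example \ref{example}). The theorem applies to every connected linear semisimple group, by pull-back to the simply connected form.

If the norms are compared on boundedly many $K$-types instead of one vector, then $\delta(\chi)$ disappears, together with the assumptions on $G$ and $V$. Let $\F(\chi,B)$ be the set of $K$-types with an extremal weight at distance at most $B$ from the Weyl group orbit of $\Re\chi$. Its cardinality is bounded in terms of $G$ and $B$.

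\begin{thm}\label{second}
For every $r$ there is an $N$, depending only on $G$ and $r$, with the following property. Let $V$ be a Harish-Chandra module annihilated by $(\ker\chi)^r$, and let $p,q$ be $G$-continuous norms on $V$ of growth $r$. If $p\le q$ on $V[\gamma]$ for all $\gamma\in\F(\chi,N)$, then $p\le N q_N$ on $V$.
\end{thm}

Every Harish-Chandra module is a finite direct sum of modules of this kind, so Theorem \ref{second} contains the Casselman--Wallach theorem. That theorem is not used in the proofs.

The closest earlier results are local in the parameter. The estimates of \cite[Sect.~11.3 and Appendix A]{BK} are uniform on compact sets of induction parameters, and Wallach \cite{W3} proves holomorphic dependence in families. Bernstein, Ganguly, Kr\"otz, Kuit and Sayag \cite{BGKKS} study the order $k$. They find its optimal value for the unitary minimal principal series, and bound it uniformly on the discrete series and on the minimal principal series. Gimperlein and Kr\"otz \cite{GK} obtain lower bounds for matrix coefficients which are explicit in the $K$-type and in the radius of a ball in $G$, with constants depending on $V$. We know of no earlier result that controls $C$ on the whole admissible, or unitary, dual. Our argument is by contradiction and gives no explicit value of $N$.

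Sections \ref{s:norms} and \ref{s:standard} collect estimates for derivatives, discrete series and intertwining operators, all polynomial in the parameters.

Sections \ref{s:const} and \ref{s:lower} prove Theorem \ref{second}. A sequence of counterexamples yields matrix coefficients whose components in $\F(\chi,B)$ decay faster than any power of the parameter. We apply to this sequence, modulo such errors, the descent by constant terms due to Harish-Chandra and Langlands (see \cite[Ch.~4, 5]{W1}). The Plancherel theorem turns the outcome into a vector of an actual standard module. A variant of the Dirac sequence of \cite[Appendix A]{BK} shows that this vector vanishes.

Section \ref{s:one} deduces Theorem \ref{main}. The remaining $K$-types form a simple module of bounded dimension over a fixed algebra, and its trace form has polynomial arithmetic height. A Diophantine inequality of Brownawell then gives a quantitative form of Burnside's theorem. Section \ref{s:app} contains applications.

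\section{Harish-Chandra modules: norms and $K$-types}\label{s:norms}

Let $\gf=\kf+\pf$ be the Cartan decomposition, $\tf\subset\kf$ a Cartan subalgebra, $\hf$ its centralizer in $\gf$, and $W$ the complex Weyl group. Infinitesimal characters are points of $\hf_\C^*/W$. Real parts refer to the real form of $\hf_\C^*$ spanned by the algebraic characters, which contains $i\tf^*$. Since $N_K(\tf)$ acts on $\hf$ through $W$, the condition defining $\F(\chi,B)$ holds for all extremal weights of a $K$-type if it holds for one.

We write $|\tau|$ for the length of an extremal weight of $\tau$, and $P_\tau$ for the isotypic projection. For $v\in V$ the vector $P_\tau\pi(g)v\in V$ does not depend on the completion \cite[Sect.~6.1]{BK}. We denote right derivatives by $R_D$ and left derivatives by $L_D$, where $L_Yf(g)=\frac d{dt}f(e^{tY}g)|_{t=0}$.

The letter $C$ denotes constants which may change from line to line. Outside the arguments with sequences in Sections \ref{s:const} and \ref{s:lower}, they depend only on $G$, on $r$, and on fixed auxiliary data such as elements of $\U(\gf)$. Put $T_\tau=2+|\chi|+|\tau|$. For a norm of growth $r$, the operator $P_\tau$ has norm at most $C(\dim\tau)^2\le T_\tau^C$.

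\begin{lem}\label{deriv}
Let $V$ be annihilated by $(\ker\chi)^r$ and let $p$ have growth $r$.
\begin{enumerate}
\item For $D\in\U(\gf)$ and $v\in V[\tau]$ we have $p(Dv)\le T_\tau^C\,p(v)$.
\item For every $j$ there is a $k=k(G,r,j)$ such that $\sum_\tau T_\tau^j\,p(P_\tau v)\le C p_k(v)$ for $v\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Laplace element $\Delta\in\U(\gf)$ is the Casimir element plus $2\Delta_\kf$. Hence $(\Delta-c)^rv=0$ for a scalar $c=O(T_\tau^2)$, and $\Delta^mv=\sum_{i<r}c_i\Delta^iv$ with $c_i=O(T_\tau^{2m})$. Elliptic regularity \cite[Sect.~3.3]{BK} gives
\begin{equation}\label{elliptic}
v=\pi(f_1)\Delta^mv+\pi(f_2)v ,
\end{equation}
with fixed compactly supported functions $f_1,f_2$ which have any prescribed number of derivatives when $m$ is large. Apply $D$, and move $D$ and the $\Delta^i$ onto $f_1$ and $f_2$.

(2) If $z\in\cZ(\gf)$ and $|\chi(z)|\ge1$, expanding $(z-\chi(z))^rv=0$ gives $|\chi(z)|p(v)\le Cp_k(v)$. Applied to generators of $\cZ(\gf)$, this shows that each power of $1+|\chi|$ costs a bounded number of derivatives. Powers of $\Delta_\kf$ supply any required decay in $|\tau|$.
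\end{proof}

\section{Discrete series and standard modules}\label{s:standard}

\subsection{Differential equations}
Fix a minimal parabolic subgroup. Let $Q=MAU$ be the Langlands decomposition of a standard parabolic subgroup, $K_M=K\cap M$, and let $A_M^-$ be the closed negative chamber of $M$, so that $M=K_MA_M^-K_M$. Let $\rho_Q$ and $\rho_M$ be the usual half sums.

For a simple restricted root $\alpha$ of $M$, define $H\in\af_M$ by $\alpha(H)=-1$ and $\beta(H)=0$ for the other simple roots $\beta$. Let $\nf\subset\mf$ be the sum of the root spaces with $\beta(H)<0$. Every element of $A_M^-$ is of the form $ae^{sH}$ with $a\in A_M^-$, $a^\alpha=1$ and $s\ge0$.

The element $H$ is integral over the image of $\cZ(\mf)$ under the Harish-Chandra projection along $\nf\,\U(\mf)$. So there is a fixed identity $H^d+\sum_{i<d}z_iH^i=\sum_lY_lD_l$, with $z_i\in\cZ(\mf)$, $D_l\in\U(\mf)$, and $Y_l\in\nf$ of weight $\beta_l$. If a function $f$ on $M$ has infinitesimal character $\chi_M$, it follows that
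\begin{equation}\label{ode}
P(\partial_s)f(ae^{sH})=\sum_l(ae^{sH})^{\beta_l}\,(L_{Y_l}R_{D_l}f)(ae^{sH}).
\end{equation}
Here $(ae^{sH})^{\beta_l}\le e^{-s}$, and $P$ is monic of degree $d$ with roots $(w\chi_M+\rho_M)(H)$, for $w$ in the complex Weyl group of $\mf$. We shall factor $P$ and solve $y'-xy=h$ by one of the formulas
\begin{align}
y(s)&=e^{xs}y(0)+\int_0^se^{x(s-t)}h(t)\,dt,\label{fwd}\\
y(s)&=e^{x(s-s')}y(s')-\int_s^{s'}e^{x(s-t)}h(t)\,dt.\label{bwd}
\end{align}

\subsection{Discrete series}
The next lemma rests on a uniform decay estimate of the kind proved by Trombi and Varadarajan \cite{TV}. We include the short argument.

\begin{lem}\label{discrete}
Let $\sigma$ be a discrete series representation of $M$ and let $v,v'$ be $K_M$-isotypic unit vectors. Let $T\ge2$ bound their types and the infinitesimal character of $\sigma$. Then $|\la\sigma(m)v,v'\ra|\ge T^{-C}$ for some $m\in M$ with $\|m\|\le T^C$.
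\end{lem}

\begin{proof}
Put $f(m)=\la\sigma(m)v,v'\ra$. By \cite{CHH} and Lemma \ref{deriv}, each derivative of $f$ is bounded by $T^C\Xi$, where $\Xi$ is Harish-Chandra's function on $M$.

Fix $\alpha$. The infinitesimal character of $\sigma$ is integral on $[\mf,\mf]$. Hence the roots $x_1,\dots,x_d$ of $P$ lie in $\rho_M(H)+2c\Z$ for a fixed $c\in(0,\frac12]$. Put $y_i(s)=\prod_{l\le i}(\partial_s-x_l)f(ae^{sH})$. For small $\epsilon>0$, \eqref{ode} gives
\begin{equation}\label{dsbound}
|y_i(s)|\le C_\epsilon T^Ca^{\rho_M}\|a\|^\epsilon e^{(\rho_M(H)-c)s}
\end{equation}
for $i=d$. The same bound holds for all $i$ at $s=0$.

The bound descends from $i$ to $i-1$. If $x_i\le\rho_M(H)-2c$, use \eqref{fwd}. If $x_i\ge\rho_M(H)$, use \eqref{bwd} with $s'\to\infty$; the boundary term tends to $0$ because $f$ is a Harish-Chandra Schwartz function. So \eqref{dsbound} holds for $i=0$. At each point of $A_M^-$ choose the $\alpha$ for which $s$ is largest, and apply the result to the $K_M$-translates of $v$ and $v'$. We obtain
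\[
|f(m)|\le T^C\,\Xi(m)\|m\|^{-c'}
\]
with a fixed $c'>0$.

Now $\int_M|f|^2$ is the inverse of the formal degree, hence at least $T^{-C}$. By the decay estimate, half of this integral comes from a ball $\|m\|\le T^{C}$. That ball has polynomial volume, and the lemma follows.
\end{proof}

\subsection{Standard modules}
Let $\sigma$ be a discrete series representation of $M$, with Harish-Chandra parameter $\lambda$. After conjugation we regard $\lambda$ as an element of $i\tf^*$. For $\nu\in\af_\C^*$ let $I(\sigma,\nu)$ be the representation on functions with
\[
\phi(uamg)=a^{\nu+\rho_Q}\sigma(m)\phi(g).
\]
Its infinitesimal character is $\lambda+\nu$, and its restriction to $K$ does not depend on $\nu$. We give it the norm of $L^2(K)$.

We use the following results of Vogan \cite[Sect.~6.5, 6.6]{V}. A lowest $K$-type $\tau_0$ of $I(\sigma,\nu)$ has multiplicity one, and it has an extremal weight within a distance of $\lambda$ bounded in terms of $G$. If $\Re\nu$ is strictly dominant, then $\tau_0$ occurs in the Langlands quotient, which is the image of
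\[
J(\nu)\phi(g)=\int_{\bar U}\phi(\bar ug)\,d\bar u .
\]

\begin{lem}\label{cfunction}
Suppose that $\Re\la\nu,\beta^\vee\ra\ge1$ for all roots $\beta$ of $\uf$. Then every $\xi$ of type $\tau_0$ satisfies $\|J(\nu)\xi\|\ge(2+|\lambda+\nu|)^{-C}\|\xi\|$.
\end{lem}

\begin{proof}
By Arthur \cite[Theorem 2.1 and Sect.~3]{A}, $J(\nu)=n(\nu)\mathcal R(\nu)$, where $\mathcal R(\nu)$ is rational in $\nu$ on each $K$-type and unitary for imaginary $\nu$. The scalar $n(\nu)$ is a quotient of archimedean $L$-factors. Up to a fixed constant it is a product of boundedly many terms $\Gamma_\R(z)/\Gamma_\R(z+1)$ or $\Gamma_\C(z)/\Gamma_\C(z+1)$. In each term $\Re z\ge\Re\la\nu,\beta^\vee\ra$ for some root $\beta$ of $\uf$, and $|z|\le C(1+|\lambda+\nu|)$. So $n$ has neither zeros nor poles in the open chamber, and Stirling's formula gives $|n(\nu)|\ge(2+|\lambda+\nu|)^{-C}$.

On the type $\tau_0$, the operator $\mathcal R(t\Re\nu+i\operatorname{Im}\nu)$ is a fixed isometry multiplied by a rational function of $t\in\C$. This function has modulus one on $i\R$. By Vogan's result it has neither zeros nor poles for $\Re t>0$. By reflection it has none at all, so it is constant. Take $t=1$.
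\end{proof}

\section{Constant terms of sequences of eigenfunctions}\label{s:const}

\subsection{Moderate and negligible sequences}
Fix a sequence $T=(T_n)$ tending to infinity, infinitesimal characters $\chi=(\chi_n)$ with $|\chi_n|\le T_n$, and a free ultrafilter on the indices. Until the end of the proof of Proposition \ref{vanish}, objects are sequences and the index is suppressed. A property is required only on a set of indices belonging to the ultrafilter. Constants are independent of $n$.

Write $x\preceq y$ if $|x|\le T^\epsilon|y|$ for each $\epsilon>0$. A sequence $x$ of numbers or vectors is \emph{moderate} if $x\preceq T^C$ for some $C$, and \emph{negligible} if $x\preceq T^{-C}$ for all $C$. Moderate sequences of complex numbers, modulo negligible ones, form A.~Robinson's field $\mathbb K$. It is algebraically closed, because the roots of a monic polynomial with moderate coefficients are moderate.

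For $S\subset G$, let $S^\sharp$ be the set of sequences $g$ in $S$ with $\|g\|$ moderate. An estimate which is valid at every point of $G^\sharp$ is uniform on each ball $\|g\|\le T^j$: take for $g_n$ a worst point. It can therefore be integrated over such balls.

Let $\A$ consist of the sequences $f$ of smooth functions on $G$ for which there is a $\kappa$ such that
\[
R_Df(g)\preceq T^{C(D)}\|g\|^\kappa\qquad(g\in G^\sharp,\ D\in\U(\gf)).
\]
We identify two such sequences if their difference is negligible at each point of $G^\sharp$. Difference quotients with step $T^{-j}$ show that this identification is compatible with differentiation. Then $\A$ is a vector space over $\mathbb K$. It is stable under left and right translation by $G^\sharp$, and under left and right differentiation.

We shall take limits in $\A$. Suppose that $f^{(j)}\in\A$, and that for some $c>0$ and $\kappa$
\begin{equation}\label{cauchy}
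R_D(f^{(j+1)}-f^{(j)})(g)\preceq T^{C(D)-cj}\|g\|^\kappa
\end{equation}
for all $j$, $D$ and $g\in G^\sharp$. If $j_n\to\infty$ slowly enough, then $f=(f_n^{(j_n)})$ lies in $\A$, and $f-f^{(j)}$ obeys the same bounds. This is the usual diagonal argument, since only countably many $j$, basis elements $D$ and balls are involved. We write $f=\lim f^{(j)}$.

Let $\X$ be the space of $f\in\A$ which have infinitesimal character $\chi$ and satisfy
\begin{equation}\label{blind}
\int_Kf(g_1kg_2)\,\overline{\tr\gamma(k)}\,dk=0\quad\text{in }\mathbb K
\end{equation}
for all $g_1,g_2\in G^\sharp$, all fixed $B$, and all sequences $\gamma$ in $\F(\chi,B)$. It is stable under translations, derivatives and limits.

\subsection{Descent to a Levi subgroup}

\begin{prop}\label{descent}
If $\X\ne0$, there are a standard parabolic subgroup $Q=MAU$, a nonzero $F\in\X$, and parameters $\chi_M$, $\nu$ with $\chi_M+\nu\in W\chi$ and $\Re\nu$ bounded, such that:
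\begin{enumerate}
\item $F(uag)=a^{\nu+\rho_Q}F(g)$ for $u\in U^\sharp$, $a\in A^\sharp$ and $g\in G^\sharp$;
\item the functions $m\mapsto F(mg)$ have infinitesimal character $\chi_M$;
\item for every $b$ there is a $\kappa$ such that, for $D\in\U(\mf)$ and $D'\in\U(\gf)$,
\[
L_DR_{D'}F(mg)\preceq T^{C(b,D,D')}\|m\|^{-b}\|g\|^\kappa\qquad(m\in M^\sharp,\ g\in G^\sharp).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\X_Q$ be the space of left $U^\sharp$-invariant elements of $\X$. We have $\X_G\neq0$. Choose $Q$ minimal with $\X_Q\ne0$.

The algebra $\cZ(\mf+\af)$ acts on $\X_Q$ by left derivatives, and it is finite over the image of $\cZ(\gf)$. So it has a joint eigenvector $f\in\X_Q$. The eigenvalue is given by some $\chi_M+\nu\in W\chi$, with $L_Hf=(\nu+\rho_Q)(H)f$ for $H\in\af$. If $\Re\nu(H)$ were unbounded above, \eqref{bwd} with $s=0$ and $s'=\log T$ would give $f=0$. Thus $\Re\nu$ is bounded, and \eqref{fwd} gives (1) for $f$.

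Let $F$ be the left convolution of $f$ with an approximate identity on $M$ of width $T^{-j}$. For a large fixed $j$ we have $F\ne0$. Moreover $F\in\X_Q$, and $F$ satisfies (1) and (2).

To prove (3), consider the functions $\psi=L_DR_{D'}[F(k\,\cdot)]\in\X_Q$, where $k\in K_M^\sharp$. Call $\Lambda\in\af_M^*$ a \emph{bound} if, for some $\kappa$,
\[
\psi(ag)\preceq T^{C(D,D')}a^\Lambda\|g\|^\kappa\qquad(a\in(A_M^-)^\sharp,\ g\in G^\sharp)
\]
for all these $\psi$. Bounds exist, since the left derivatives fall on the approximate identity. We claim that $\Lambda+\alpha/2$ is a bound whenever $\Lambda$ is a bound and $\alpha$ is a simple root of $M$. Repeated use of the claim gives (3).

Let $H$, $\nf$ and $P(x)=\prod_{l=1}^d(x-x_l)$ belong to $\alpha$ as in \eqref{ode}. The $x_l$ are moderate. Put
\[
\psi_i=\prod_{l\le i}(L_H-x_l)\psi,\qquad \mu_i=\Lambda(H)-1+\frac{d-i}{2d}.
\]
We show by descending induction on $i$ that, for all $\psi$,
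\begin{equation}\label{step}
\psi_i(ae^{sH}g)\preceq T^{C(D,D')}a^\Lambda e^{\mu_is}\|g\|^{\kappa'},
\end{equation}
where $a\in(A_M^-)^\sharp$, $a^\alpha=1$ and $0\le s=O(\log T)$. The case $i=0$ is the claim.

For $i=d$, apply \eqref{ode} to $m\mapsto\psi(mg)$. The right derivatives by $D_l$ in the variable $m$ become right derivatives on $G$ by $\Ad(g^{-1})D_l$. This increases $\kappa$ by an amount independent of $D$ and $D'$, and gives \eqref{step}.

Assume \eqref{step} for $i+1$, and put $x=x_{i+1}$. If $\Re x\le\mu_i$, then \eqref{fwd} gives \eqref{step} for $i$. Suppose that $\Re x>\mu_i$. Set $s_j=j\log T$ and
\[
f^{(j)}(g)=e^{-xs_j}\psi_i(e^{s_jH}g).
\]
These functions lie in $\X_Q$, and
\[
(f^{(j+1)}-f^{(j)})(g)=\int_{s_j}^{s_{j+1}}e^{-xs}\psi_{i+1}(e^{sH}g)\,ds .
\]
So \eqref{cauchy} holds with $c=1/2d$, and there is a limit $f^\infty\in\X_Q$.

If $Y\in\nf$ has weight $\beta$, then
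\[
L_Yf^{(j)}(g)=e^{(\beta(H)-x)s_j}(L_Y\psi_i)(e^{s_jH}g)\preceq T^{C}e^{(\Lambda(H)-1-\Re x)s_j}\|g\|^\kappa .
\]
The right side is at most $T^{C-j/2d}\|g\|^\kappa$. Therefore $L_Yf^\infty=0$, and $f^\infty$ is left invariant under the unipotent radical of a parabolic subgroup strictly smaller than $Q$. By minimality, $f^\infty=0$.

Now apply \eqref{bwd} with $s'=s+s_j$. The boundary term is $f^{(j)}(ae^{sH}g)$, which tends to zero, and the integral satisfies \eqref{step}. This completes the induction.
\end{proof}

\section{Lower bounds for matrix coefficients}\label{s:lower}

\subsection{The vanishing theorem}

\begin{prop}\label{vanish}
We have $\X=0$.
\end{prop}

\begin{proof}
Otherwise take $F$ from Proposition \ref{descent}. After a right translation, $F(1)\ne0$.

\emph{Step 1: a discrete series representation.}
Let $\theta\in C_c^\infty(\R)$ be equal to $1$ near $0$, and put $\theta_j(m)=\theta(\|m\|/T^j)$. Let $j=j_n$ tend slowly to infinity, and define
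\[
y_k(m)=\theta_j(m)F(mk)\qquad(m\in M,\ k\in K).
\]
By Proposition \ref{descent}(3), each derivative of $y_k(m)$ in $m$ and $k$ has moderate norm in $L^1(M)$ and $L^2(M)$, uniformly in $k$. The $L^2$-norm of $y=y_1$ is not negligible. On the other hand, $(z-\chi_M(z))y$ is negligible in $L^2(M)$ for each $z\in\cZ(\mf)$.

We use Harish-Chandra's Plancherel theorem for $M$ \cite{HC}, in which formal degrees and Plancherel densities are polynomially bounded in the infinitesimal character. For a tempered representation $\sigma$ put $\hat y(\sigma)=\int_My(m)\sigma(m)^{-1}dm$. Since $K_M$-types have multiplicities bounded by their dimensions, the $L^1$-bounds give $\|\hat y(\sigma)\|_{HS}\le T^{C}$ uniformly in $\sigma$.

Fix $l>0$. If an infinitesimal character has distance at least $T^{-l}$ from $\chi_M$, it differs from $\chi_M$ by at least $T^{-C(l+1)}$ on one of a fixed set of generators of $\cZ(\mf)$. Such representations therefore contribute negligibly to $\|y\|_2^2$. The remaining representations outside the discrete series have Plancherel measure at most $T^{C-l}$, with $C$ independent of $l$.

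Take $l$ large. The number of remaining discrete series representations is bounded. So one of them, say $\sigma$, has $\|\hat y(\sigma)\|_{HS}$ not negligible. Its parameter $\lambda$ is within distance $1$ of $\chi_M$. All operators $\sigma(D)\hat y(\sigma)$, $D\in\U(\mf)$, have moderate norm. Truncating to $K_M$-types of moderate size, we find a unit vector $u$ for which $\hat y(\sigma)u$ is not negligible.

\emph{Step 2: a vector in a standard module.}
Define $\phi\in I(\sigma,\nu)$ by its restriction to $K$:
\[
\phi(k)=\int_My_k(m)\sigma(m)^{-1}u\,dm .
\]
Then $\phi(1)$ is not negligible. Every $R_D\phi$ has moderate supremum on $K$. As $\Re\nu$ is bounded, there is a $\kappa$ with
\begin{equation}\label{lip}
\|R_Y\phi(g)\|\le T^C\|g\|^\kappa\qquad(g\in G)
\end{equation}
for $Y$ in a basis of $\gf$.

By parts (1) and (3) of Proposition \ref{descent}, for $g\in G^\sharp$ the vector $\phi(g)$ is the limit, as $j\to\infty$, of $\int_M\theta_j(m)F(mg)\sigma(m)^{-1}u\,dm$. Thus \eqref{blind} implies that
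\begin{equation}\label{blind2}
P_\gamma R(g)\phi\ \text{ is negligible for $g\in G^\sharp$, $B$ fixed, and $\gamma\in\F(\chi,B)$},
\end{equation}
where $R(g)$ denotes right translation.

\emph{Step 3: a Dirac sequence.}
Fix a large integer $l$. Let $h(g)$ be the $2l$-th power of the determinant of
\[
\bar\uf\xrightarrow{\ \Ad(g)\ }\gf\longrightarrow\gf/\mathfrak q\cong\bar\uf .
\]
This is a matrix coefficient of a fixed finite dimensional representation. It satisfies $h(uamg)=a^{-4l\rho_Q}h(g)$ and $h|_{\bar U}=1$.

Put $\nu'=-\bar\nu+4l\rho_Q$, and let $\xi_0\in I(\sigma,\nu')$ be a unit vector in a lowest $K$-type $\tau_0$. After a translation by $K$, Lemma \ref{cfunction} shows that
\[
u_1=\int_{\bar U}\xi_0(\bar u)\,d\bar u
\]
is not negligible. The $A$-component $a(\bar u)$ of $\bar u$ in $G=UAMK$ satisfies $a(\bar u)^{\rho_Q}\le C\|\bar u\|^{-c}$ for some $c>0$. Hence $\|\xi_0(\bar u)\|\le T^C\|\bar u\|^{-b}$, where $b$ is as large as we wish if $l$ is large.

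The vector $\xi=h\xi_0$ lies in $I(\sigma,-\bar\nu)$. Its $K$-types occur in the tensor product of $\tau_0$ with a fixed representation. Since $\Re\chi$ is conjugate to $\lambda+O(1)$, they belong to $\F(\chi,B)$ for a fixed $B$. By \eqref{blind2}, the pairing
\[
\int_K\la\phi(kg),\xi(k)\ra\,dk=\mathrm{const}\cdot\int_{\bar U}\la\phi(\bar ug),\xi_0(\bar u)\ra\,d\bar u
\]
is negligible for all $g\in G^\sharp$.

Choose $H\in\af$ with $\beta(H)\le-1$ for all roots $\beta$ of $\uf$. Replace $g$ by $e^{sH}g$, where $s=j\log T$, and cancel the factor $e^{s(\nu+\rho_Q)(H)}$. We find that
\[
\int_{\bar U}\la\phi(e^{-sH}\bar ue^{sH}g),\xi_0(\bar u)\ra\,d\bar u
\]
is negligible. By \eqref{lip},
\[
\|\phi(e^{-sH}\bar ue^{sH}g)-\phi(g)\|\le T^{C-j}\|\bar u\|^{\kappa'},
\]
where $C$ does not depend on $j$, and $\kappa'$ depends neither on $j$ nor on $l$. For $l$ large we may therefore let $j\to\infty$, and conclude that $\la\phi(g),u_1\ra$ is negligible.

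In particular, $\la\sigma(m)\phi(1),u_1\ra$ is negligible for every $m\in M^\sharp$. Both $\phi(1)$ and $u_1$ have a non-negligible $K_M$-isotypic component of moderate type. By integration over $K_M\times K_M$, the matrix coefficient of these components is negligible on $M^\sharp$ as well. This contradicts Lemma \ref{discrete}.
\end{proof}

\subsection{The uniform lower bound}

\begin{thm}\label{lower}
For every $r$ there is an $N_0$ with the following property. If $V$ is annihilated by $(\ker\chi)^r$, if $p$ has growth $r$, and if $v\in V[\tau]$, then
\[
p(v)\le T_\tau^{N_0}\max_{\gamma\in\F(\chi,N_0)}\ \sup_{\|g\|\le T_\tau^{N_0}}p(P_\gamma\pi(g)v).
\]
\end{thm}

\begin{proof}
Suppose that $(V_n,\chi_n,p_n,\tau_n,v_n)$ violates the inequality for $N_0=n$, and normalize by $p_n(v_n)=1$. Put $T_n=\max(n,T_{\tau_n})$. Then $T_{\tau_n}^n\ge T_n^{n/\log_2n}$ for $n\ge2$. So $P_\gamma\pi(g)v$ is negligible for $g\in G^\sharp$ and $\gamma\in\F(\chi,B)$, for each fixed $B$.

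Choose functionals $\ell_n$ of norm one on the completions, with $\ell_n(v_n)=1$, and put $f(g)=\ell(\pi(g)v)$. By Lemma \ref{deriv}, $f$ is a nonzero element of $\A$, and it satisfies \eqref{blind}. Apply operators $z-\chi(z)$, for generators $z$ of $\cZ(\gf)$, as long as the result is nonzero. After fewer than $r$ steps we reach a nonzero element of $\X$, contrary to Proposition \ref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that $p\le q$ on $V[\gamma]$ for $\gamma\in\F(\chi,N_0)$. For $v\in V[\tau]$, and $g$ and $\gamma$ as in Theorem \ref{lower}, we have
\[
p(P_\gamma\pi(g)v)\le q(P_\gamma\pi(g)v)\le T_\tau^C\,q(v).
\]
Hence
\begin{equation}\label{ontypes}
p(v)\le T_\tau^C\,q(v)\qquad(v\in V[\tau]).
\end{equation}
Sum over $\tau$ and apply Lemma \ref{deriv}(2).
\end{proof}

\section{Reduction steps: from finitely many $K$-types to one vector}\label{s:one}

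From now on $G$ is connected and semisimple, so $K$ is connected. Let $V$ be irreducible, with infinitesimal character $\chi$ and a norm of growth $r$. Put $T=2+|\chi|$ and $\delta=\delta(\chi)$. By the Langlands classification, $V$ is a subquotient of some $I(\sigma,\nu)$ in which $\Re\nu-\rho$ is the leading exponent of $V$. The growth condition gives $|\Re\nu|\le C$. We write $\chi=\lambda+\nu$.

\subsection{The $K$-types near the bottom}

\begin{lem}\label{bottom}
For every $B$ there is a $B'=B'(G,r,B)$ such that each $K$-type of $I(\sigma,\nu)$ in $\F(\chi,B)$ has multiplicity at most $B'$, and has highest weight within distance $B'$ of $\lambda$. Here the positive roots are chosen so that $\lambda$ is dominant.
\end{lem}

\begin{proof}
Let $\gf'_\C+\mathfrak v$ be the $\theta$-stable parabolic subalgebra defined by $\lambda$, and let $G'$ be the centralizer of $\lambda$. As a $K$-module, $I(\sigma,\nu)$ is cohomologically induced from a principal series $I'$ of the quasisplit group $G'$. The compact part of the center of $\gf'$ acts on $I'$ by $\lambda+O(1)$ \cite[Sect.~6.5, 6.6]{V}.

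By \cite[Theorem 5.35]{KV}, the multiplicity of the $K$-type with highest weight $\mu$ is at most the multiplicity of the $(G'\cap K)$-type with highest weight $\mu-2\rho(\mathfrak v\cap\pf_\C)$ in
\[
\bigoplus_{k\ge0}S^k(\mathfrak v\cap\pf_\C)\otimes I'.
\]
Choose a $\theta$-stable positive system containing the roots of $\mathfrak v$. Let $Z\in i\tf$ take the value $1$ on the simple roots in $\mathfrak v$, and $0$ on the others. If the $k$-th summand contributes, then $\mu(Z)\ge\lambda(Z)+k-O(1)$. If also $\mu=w\lambda+O(1)$ with $w\in W$, then $(w\lambda)(Z)\le\lambda(Z)$ forces
\[
k=O(1),\qquad(\lambda-w\lambda)(Z)=O(1).
\]

Take a reduced word $w=s_{\alpha_e}\cdots s_{\alpha_1}$. Then $\lambda-w\lambda=\sum_ic_i\alpha_i$, where
\[
c_i=\Big\la\lambda-\sum_{l<i}c_l\alpha_l,\ \alpha_i^\vee\Big\ra\ge0 .
\]
If $\alpha_i$ is a root of $\mathfrak v$, then $c_i=O(1)$ by the bound on $(\lambda-w\lambda)(Z)$. Otherwise $\la\lambda,\alpha_i^\vee\ra=0$, and $c_i=O(1)$ by induction on $i$. Thus $\mu=\lambda+O(1)$.

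The types of $I'$ which contribute therefore have highest weight $\lambda+O(1)$. There are boundedly many of them. Their dimensions are bounded, because $\lambda$ is central in $\gf'$, and so are their multiplicities in the principal series $I'$.
\end{proof}

Put $\F=\F(\chi,N_0)$. By Theorem \ref{lower}, some $\tau_0\in\F$ occurs in $V$. Let $E^*$ be the sum of all $K$-types of length at most $2B'$, where $B'$ belongs to $B=N_0$. If $\mu$ and $\mu_0$ are dominant, then the type of highest weight $\mu$ occurs in the tensor product of the type $\mu_0$ with the type of extremal weight $\mu-\mu_0$. Hence every $\gamma\in\F$ which occurs in $V$ is contained in $\tau_0\otimes E^*$. The representation $E$ depends only on $G$ and $r$.

\subsection{The trace form}
Consider the algebra and the functor
\[
\B=(\U(\gf)\otimes\End E)^K,\qquad \M(V')=\Hom_K(\tau_0,V'\otimes E).
\]
The algebra $\B$ is finitely generated, because its associated graded algebra is finite over $S(\gf_\C)^K$. The functor $\M$ is exact and takes values in $\B$-modules. By Lemma \ref{bottom}, the dimension of $\M(I(\sigma,\nu'))$, which is independent of $\nu'$, is at most a number $m=m(G,r)$.

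If $V_1,\dots,V_e$ are inequivalent and irreducible, then $\B$ maps onto $\prod_i\End\M(V_i)$. This is the argument of Harish-Chandra and of Lepowsky and McCollum \cite{LM}. Indeed, the $V_i\otimes E$ are inequivalent simple modules over $\U(\gf)\otimes\End E$. By Jacobson density, any family of $K$-endomorphisms of their $\tau_0$-components is induced by an element of that algebra, and we average this element over $K$.

Fix a number field $k_0$ over which $\gf_\C$, $K_\C$, an Iwasawa decomposition and $E$ are defined, and which splits $\gf_\C$ and $K_\C$. Choose generators of $\B$ defined over $k_0$. Let $b_1,b_2,\dots$ be the finitely many words of length at most $m^2$ in them. They span the image of $\B$ in any module of dimension at most $m$. Put
\[
\Gamma(\nu')=\Big(\tr\big(b_ib_j\mid\M(I(\sigma,\nu'))\big)\Big)_{i,j}\qquad(\nu'\in\af_\C^*).
\]
The rank of a trace form is the dimension of the semisimple quotient of the image algebra. Hence
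\begin{equation}\label{rank}
\rank\Gamma(\nu')=\sum_{V'}(\dim\M(V'))^2,
\end{equation}
where $V'$ runs through the distinct composition factors of $I(\sigma,\nu')$. As coordinates on $\af^*$ we use a basis of the lattice of algebraic characters of $MA$.

\begin{lem}\label{height}
The entries of $\Gamma$ are polynomials in $\nu'$ of degree at most $C$. Their coefficients are algebraic numbers of degree at most $C$ and height at most $T^C$.
\end{lem}

\begin{proof}
Polynomiality and the bound on the degree are visible in the compact picture. By interpolation it suffices to treat the values at boundedly many fixed lattice points $\nu'$. At such a point, $\lambda+\nu'$ is rational with bounded denominator. Let $V'$ be a composition factor of $I(\sigma,\nu')$, and let $b=b_ib_j$. Since $\dim\M(I(\sigma,\nu'))\le m$, it suffices to treat $t=\tr(b\mid\M(V'))$.

Embed $V'$ in a minimal principal series $I(\sigma_0,\nu_0)$. Then $\nu_0$ is rational with bounded denominator, and $|\nu_0|\le CT$. By Frobenius reciprocity, $\M(I(\sigma_0,\nu_0))$ is a space of linear maps from $\tau_0\otimes E^*$ to $\sigma_0$. The Iwasawa decomposition of $\U(\gf)$ shows that $b$ acts on it by composition with an operator $b(\nu_0)$ on $\tau_0\otimes E^*$. This operator is a fixed polynomial in $\nu_0$, with coefficients in $\U(\kf)\otimes\End E^*$ defined over $k_0$.

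In a Kostant lattice of $\tau_0$, a fixed integer multiple of $b(\nu_0)$ has entries in the ring of integers of $k_0$. Each Galois conjugate of $b(\nu_0)$ is an operator of the same shape, and so has eigenvalues of modulus at most $T^C$. Hence a fixed integer multiple of $t$ is an algebraic integer all of whose conjugates are bounded by $T^C$.

Finally, an automorphism of $\C$ over $k_0$ carries $V'$ to an irreducible Harish-Chandra module with the same infinitesimal character. The number of such modules is bounded in terms of $G$. So $t$ has bounded degree.
\end{proof}

Let $\Delta_\chi$ be the set of roots $\alpha$ with $\la\chi,\alpha^\vee\ra\in\Z$. Let $S$ be the affine space of all $\nu'\in\af_\C^*$ for which $\nu'-\nu$ is orthogonal to $\Delta_\chi$. The next proof uses the Zariski density of lattice translates, a device familiar from the theory of highest weight modules.

\begin{lem}\label{constant}
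There is a $c=c(G)>0$ such that $\rank\Gamma(\nu')=\rank\Gamma(\nu)$ for all $\nu'\in S$ with $|\nu'-\nu|<c\delta$.
\end{lem}

\begin{proof}
For small $c$, these $\nu'$ have the same integral roots as $\nu$, and so define the same space $S$. It therefore suffices to show, for an arbitrary $\nu$, that $\rank\Gamma(\nu)$ is the generic rank of $\Gamma$ on $S$.

Let $\mu\in\af^*$ be twice an algebraic character and orthogonal to $\Delta_\chi$. The translation functor from $\chi$ to $\chi+\mu$ is an equivalence of categories, since the values on the integral coroots are unchanged. On characters it is coherent continuation by $\mu$. In particular, it takes the class of $I(\sigma,\nu)$ to the class of $I(\sigma,\nu+\mu)$; see \cite[Ch.~7]{V} and \cite[Ch.~VII]{KV}.

We check that it preserves the $K$-characters of the composition factors. The character of such a factor is an integral combination of standard characters from the block of $I(\sigma,\nu)$. The parameters in a block are connected by cross actions and Cayley transforms in integral roots \cite[Theorem 9.2.11]{V}. (For singular $\chi$, apply this at a regular lattice translate and continue coherently to $\chi$.) These operations fix $\mu$. So for each of the parameters, the Cartan involution sends $\mu$ to $-\mu$, and $e^\mu$ is trivial on the compact part of the Cartan subgroup. Continuation by $\mu$ thus changes only continuous parameters, which do not affect $K$-characters.

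By \eqref{rank}, $\rank\Gamma(\nu+\mu)=\rank\Gamma(\nu)$. The points $\nu+\mu$ are Zariski dense in $S$, and the lemma follows.
\end{proof}

\subsection{A quantitative Burnside theorem}
We use the following inequality of Brownawell \cite{Br}. Consider polynomials with integer coefficients of height at most $T$, whose number, degrees and number of variables are bounded. Suppose that they have no common complex zero within distance $\varepsilon\le1$ of a point $x$ with $|x|\le T$. Then one of them has modulus at least $(\varepsilon/T)^C$ at $x$.

The same holds for algebraic coefficients of bounded degree and height at most $T$. To see this, treat each coefficient as a new variable and add its minimal polynomial to the system. Distinct conjugates are at least $T^{-C}$ apart.

\begin{prop}\label{burnside}
Let $p,q$ be norms on $V$ of growth $r$. For $\gamma,\gamma'\in\F$, $u\in V[\gamma]$ and $v\in V[\gamma']$ we have
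\[
p(v)\,q(u)\le(T/\delta)^C\,p(u)\,q(v).
\]
\end{prop}

\begin{proof}
Let $e=\rank\Gamma(\nu)$. Apply Brownawell's inequality at $\nu$ to the linear equations of $S$ together with all $e\times e$ minors of $\Gamma$. By Lemmas \ref{height} and \ref{constant}, one of the minors has modulus at least $(\delta/T)^C$ at $\nu$.

Fix unitary structures on $\tau_0$ and $E$. Then $p$ defines a norm on $V\otimes E$, hence an operator norm $\|\cdot\|_p$ on $\M(V)$, and then one on $\End\M(V)$. By Lemma \ref{deriv} we have $\|b_i\|_p\le T^C$, and likewise $\|b_i\|_q\le T^C$.

Let $X\in\End\M(V)$. Extend $X$ by zero to an element of $\prod_{V'}\End\M(V')$, the semisimple quotient in \eqref{rank}. The $b_i$ indexed by the rows of our minor form a basis of this quotient, so $X=\sum_ic_ib_i$. Pairing with the $b_j$ indexed by the columns gives
\[
\sum_ic_i\Gamma_{ij}(\nu)=n_V\tr(Xb_j\mid\M(V)),
\]
where $n_V\le m$ is the multiplicity of $V$ in $I(\sigma,\nu)$. The right side is at most $T^C\|X\|_p$ in modulus. By Cramer's rule $|c_i|\le(T/\delta)^C\|X\|_p$, and therefore
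\[
\|X\|_q\le(T/\delta)^C\|X\|_p .
\]

Given $x,y\in\M(V)$, choose a functional $\ell$ with $\|\ell\|_p^*=1$ and $\ell(y)=\|y\|_p$. For $X=x\otimes\ell$, the last inequality yields
\[
\|x\|_q\|y\|_p\le(T/\delta)^C\|x\|_p\|y\|_q .
\]
So the ratio $\|\cdot\|_p/\|\cdot\|_q$ varies on $\M(V)\setminus\{0\}$ by a factor of at most $(T/\delta)^C$.

It remains to return to $V$. Write $u\in V[\gamma]$ as $\sum_i\varphi_i(e_i)$, where $(e_i)$ is an orthonormal basis of $\gamma$ and $\varphi_i\in\Hom_K(\gamma,V)$. Compose $\varphi_i\otimes1$ with an isometric embedding $\tau_0\to\gamma\otimes E$ to get $x_i\in\M(V)$. By Schur orthogonality on $K$, the numbers $p(u)$ and $\max_i\|x_i\|_p$ agree up to a factor $C(\dim\gamma)^C\le T^C$. The same is true for $q$, and for $v$ in place of $u$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_-$ and $t_+$ be the minimum and the maximum of $p/q$ on the nonzero vectors of the spaces $V[\gamma]$, $\gamma\in\F$. Proposition \ref{burnside} gives $t_+\le(T/\delta)^Ct_-$. Apply \eqref{ontypes} to the pairs $(p,t_+q)$ and $(t_-q,p)$. For $u\in V[\tau]$ and $v\in V[\tau']$ we obtain
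\[
p(v)\le T_{\tau'}^C\,t_+\,q(v),\qquad q(u)\le T_\tau^C\,t_-^{-1}\,p(u).
\]
Their product is \eqref{types}. For general $u$ and $v$, sum over $\tau$ and $\tau'$ and use Lemma \ref{deriv}(2) for both norms.
\end{proof}

\section{Applications}\label{s:app}

We keep the assumption that $G$ is connected and semisimple. For $u\in V[\tau]$ and $v\in V[\tau']$, put
\[
\Theta=(2+|\chi|+|\tau|+|\tau'|)/\delta(\chi).
\]

\subsection{Polynomial cyclicity}
The first corollary provides, for all irreducible modules and uniformly, $L^1$-bounds of the kind obtained in \cite[Sect.~8]{BK} for a fixed minimal principal series.

\begin{cor}
For all $r$ and $j$ there is an $N$ with the following property. Let $V$ be irreducible, let $q$ have growth $r$, and let $u\in V[\tau]$ and $v\in V[\tau']$ satisfy $q(u)=q(v)=1$. Then $v=\pi(f)u$ for a function $f$ with
\[
\int_G|f(g)|\,\|g\|^j\,dg\le\Theta^N.
\]
\end{cor}

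\begin{proof}
We may assume that $j\ge r$ is an integer. The quotient of $L^1(G,\|g\|^jdg)$ by the kernel of $f\mapsto\pi(f)u$ is a Banach representation embedded in $V_q$. As $u$ is an eigenvector of $\Delta$, formula \eqref{elliptic} shows that this quotient contains $u$, and that its norm $p$ satisfies $p(u)\le\Theta^C$. By irreducibility, $p$ is a $G$-continuous norm on $V$, and it has growth $j$. Apply \eqref{types}.
\end{proof}

\subsection{The unitary dual}

\begin{cor}
There is an $N=N(G)$ with the following property. For every irreducible unitary representation $\pi$ of $G$ and all $K$-isotypic unit vectors $u,v$, there is a $g\in G$ with
\[
\|g\|\le\Theta^N,\qquad|\la\pi(g)v,u\ra|\ge\Theta^{-N}.
\]
\end{cor}

\begin{proof}
Let $p$ be the unitary norm and put $q(x)=\sup_g\|g\|^{-1}|\la\pi(g)x,u\ra|$. Both are $G$-continuous norms of growth $1$, and $q(u)\ge\|1\|^{-1}$. By \eqref{types}, $q(v)\ge\Theta^{-C}$. The matrix coefficient is bounded by $1$, so a point where the supremum is attained has both properties.
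\end{proof}

\begin{ex}\label{example}
The dependence on $\delta(\chi)$ cannot be removed. Let $G=\mathrm{SL}(2,\R)$, and let $V$ be the complementary series with $\la\chi,\alpha^\vee\ra=1-\delta$, where $\delta$ is small. Let $u$ and $v$ be unit vectors of weights $0$ and $2$, and take $p$ and $q$ as in the last proof.

The Casimir eigenvalue gives $\|Yu\|=O(\delta^{1/2})$ for $Y\in\gf$. Hence $\|\pi(g)u-u\|\le C\delta^{1/2}\log\|g\|$, and $q(x)\le C\delta^{1/2}\|x\|$ for $x\perp u$. For fixed $D\in\U(\gf)$, the vector $Dv$ has bounded norm, and its component along $u$ is $O(\delta^{1/2})$. Therefore
\[
p(v)\,q(u)\asymp1,\qquad p_N(u)\,q_N(v)=O(\delta^{1/2})
\]
for every $N$. So the constant in Theorem \ref{main} must grow at least like $\delta(\chi)^{-1/2}$.
\end{ex}

\end{document}
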